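\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\W{\mathcal W}\def\1{\mathbf 1}\def\e{\varepsilon}
\def\va{\mathsf a}\def\vb{\mathsf b}\def\vg{\mathsf g}
\DeclareMathOperator{\inter}{int}

\title{\bf Spreading in random media: a bistable counterexample with independent cells, and the Freidlin-G\"artner formula for combustion in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether reaction-diffusion equations in random media have a speed of spreading. For bistable reactions the answer is negative, even when the medium consists of independent, identically distributed cells. In every dimension $N\ge3$ we construct such a medium, in which the state $1$ invades at a linear rate, but the rescaled solution and its level sets do not converge, almost surely or in probability. For combustion and monostable reactions the answer is positive in every dimension, under stationary ergodicity alone: the rescaled solution converges almost surely in $L^1$ to the indicator function of a convex set, which obeys the Freidlin-G\"artner formula. For combustion, a shape theorem was known in dimension at most three.
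\end{abstract}

\section{Introduction}

This paper concerns solutions $0\le u\le1$ of
\begin{equation}\label{eq}
\partial_tu=\Delta u+f(x,u,\omega),\qquad t>0,\ x\in\R^N,
\end{equation}
where $\omega$ is random and $0$, $1$ are steady states. A solution is \emph{invading} if it tends to $1$ locally uniformly as $t\to+\infty$. The basic problem is to describe the region it occupies at a large time $t$, on the scale $t$.

In periodic media, for the classical reaction terms, an invading solution with compactly supported datum satisfies $u(t,tx)\to1$ inside and $u(t,tx)\to0$ outside a set
\[
\W=\{r\xi:\ \xi\in S^{N-1},\ 0\le r\le w(\xi)\}.
\]
The speed of spreading $w$ is related to the speeds $c^*(e)$ of the fronts by
\begin{equation}\label{FG}
w(\xi)=\inf_{e\cdot\xi>0}\frac{c^*(e)}{e\cdot\xi}.
\end{equation}
This goes back to G\"artner and Freidlin \cite{GF} for Fisher-KPP terms. It was extended by Weinberger \cite{W} and by Rossi \cite{Ro}, whose result covers monostable, combustion and bistable equations possessing pulsating fronts; see also \cite{GHR}. When intermediate stable states exist, the transition may split into a terrace of fronts, each with its own speed \cite{DGM,Ro,GR}. Splitting can occur for periodic bistable terms too \cite{Z2}.

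Rossi asks in \cite{Ro} whether a speed of spreading still exists when periodicity is replaced by stationary ergodicity. Positive answers are available for Fisher-KPP terms \cite{GF,LS,NX} and, in dimension one, for combustion and some bistable terms \cite{NR,Z2}. Lin and Zlato\v s \cite{LZ} obtained $\W$ and \eqref{FG} for combustion in dimension $N\le3$. Zhang and Zlato\v s \cite{ZZ} proved full homogenization in these dimensions for media with finite range of dependence. Both works use a bound on the width of the transition zone, which is false for $N\ge4$ \cite{Z1}, and their results in higher dimension are conditional.

For bistable terms in several dimensions, one would expect that at least each level of the solution has a deterministic speed, provided the medium mixes fast enough. Indeed, the counterexamples to stochastic homogenization of Ziliotto \cite{Zi} and Feldman-Souganidis \cite{FS}, which concern Hamilton-Jacobi equations, have arbitrarily long structures built into the medium, whereas a finite range of dependence leads to deterministic speeds in \cite{AC,ZZ,FI}.

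We show that this expectation is wrong, and we remove the restriction on the dimension from the shape theorem for combustion.

\medskip
Let us outline the two arguments. In the counterexample, the long structures are produced by the dynamics. The medium contains thin one-way wires, along which weak signals run ahead of the main front. The wires form $2N$ independent systems of coalescing random walks. At distance $r$ from the front, the signals of one system have density of order $r^{-1/2}$, so the points where all $2N$ systems meet have density of order $r^{-N}$. A ball of radius $t$ at distance $t$ thus contains a number of such points of order one, \emph{for every $t$}. Each of them can start a secondary invasion, which covers a macroscopic volume but cannot activate the wires. Consequently the randomness never averages out.

For nonnegative reactions we do not estimate the width of the transition zone. We use instead that heat is never destroyed. Suppose that a localized datum could heat the region ahead of $t\W$ on infinitely many scales. Every point crossed by the front acts as such a datum. A typical point would then be heated on all these scales, during disjoint time intervals, before the front arrives. This contradicts $u\le1$.

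\medskip
We assume throughout that $f$ is measurable in $\omega$ and that, for all $\omega$,
\begin{equation}\label{H1}
f\text{ is $M$-Lipschitz in }(x,s)\in\R^N\times[0,1],\qquad f(x,0,\omega)=f(x,1,\omega)=0,
\end{equation}
\begin{equation}\label{H2}
f(x,s,\omega)\ge f_0(s).
\end{equation}
Here $f_0$ is Lipschitz, $f_0(0)=f_0(1)=0$, $\int_0^1f_0>0$ and, for some $\theta\in(0,1)$, $f_0\le0$ on $[0,\theta]$ and $f_0>0$ on $(\theta,1)$. Condition \eqref{H2} excludes blocking: there are $\eta<1$ and $R_0>0$ such that every datum $u_0\ge\eta\1_{B_{R_0}}$ invades at a linear rate (Lemma \ref{basic}).

The results are stated in the next two subsections. Section \ref{sub} constructs the set $\W$. Section \ref{super} treats nonnegative reactions, and Section \ref{counter} contains the counterexample. Two elementary lemmas are proved in the appendix.

\subsection{Bistable case}

We say that $f$ is \emph{bistable} if each $f(x,\cdot,\omega)$ has exactly one zero in $(0,1)$, is negative before it and positive after it, and has derivative at most a fixed negative constant in fixed neighbourhoods of $0$ and $1$. We say that $f$ has \emph{independent cells} if, for some $P>0$,
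\[
f(x,s,\omega)=F_{\omega_n}(x-Pn,s)\quad\text{for }x\in P\big(n+[0,1)^N\big),\ n\in\Z^N,
\]
where the $\omega_n$ are i.i.d.\ and take finitely many values.

\begin{theorem}\label{main}
Let $N\ge3$ and $\delta\in(0,1/2)$. There exist a bistable reaction $f$ with independent cells satisfying \eqref{H1}-\eqref{H2}, an open ball $D$ centred on the positive $x_1$-axis, constants $\kappa>0$, $\Lambda>1$, and events $E_t^+$, $E_t^-$ with the following properties.
\begin{enumerate}
\item[(i)] For large $t$ we have $\P(E_t^\pm)\ge\kappa$, and the pairs $(E^+_{\Lambda^jt},E^-_{\Lambda^jt})$, $j\ge0$, are independent.
\item[(ii)] For every $R>0$ and all large $t$, every solution with datum
\begin{equation}\label{data}
\eta\1_{B_{R_0}}\le u_0\le\1_{\{x_1\le R\}}
\end{equation}
behaves as follows. On $E_t^+$, each cell meeting $tD$ contains a ball of radius $\kappa$ in which $u(t,\cdot)>1-\delta$. On $E_t^-$,
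\[
\sup_{tD}u(t,\cdot)<\delta,\qquad \frac1{|tD|}\int_{tD}u(t,x)\,dx\le t^{-1/5}.
\]
\end{enumerate}
\end{theorem}

Condition \eqref{data} allows both compactly supported and front-like data. By (i), almost surely each of the events $E_t^\pm$ occurs for arbitrarily large $t$, and $\P(E_t^+\cap E^-_{\Lambda t})\ge\kappa^2$. This gives the following.

\begin{corollary}\label{cor}
In this medium, let $u$ be a solution satisfying \eqref{data}, let $\lambda\in[\delta,1-\delta]$, and let $x_*$ be the centre of $D$. The quantities
\[
\int_Du(t,tx)\,dx\qquad\text{and}\qquad \operatorname{dist}\Big(x_*,\ \tfrac1t\{u(t,\cdot)\ge\lambda\}\Big)
\]
almost surely have no limit as $t\to+\infty$, and they do not converge in probability.
\end{corollary}

Thus none of these level sets has an asymptotic shape, and $u(t,t\,\cdot)$ has no limit even in the weak sense. This is different from the splitting found in \cite{Z2}: no deterministic terrace, however complicated, describes the solution. To our knowledge, it is the first example of a reaction-diffusion equation with independent cells for which the law of large numbers fails.

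\begin{remark}
The medium has to depend on $\delta$, because in any fixed medium the levels close enough to $1$ have a deterministic shape (Remark \ref{top}). Our construction needs wires that pass each other without touching, and we leave the case $N=2$ open.
\end{remark}

\subsection{Combustion and monostable cases}

Now let $f$ be \emph{stationary ergodic}: $f(x+y,s,\omega)=f(x,s,\tau_y\omega)$ for a measurable, measure preserving, ergodic action $(\tau_y)_{y\in\R^N}$. A medium with independent cells becomes such after a uniform random translation. We require that the reaction does not switch off once it has started:
\begin{equation}\label{H3}
\forall\bar s<1,\ \exists k_{\bar s}>0,\qquad f(x,s,\omega)\ge k_{\bar s}f(x,s',\omega)\ge0\quad\text{for }0\le s'\le s\le\bar s.
\end{equation}
Examples are $a(x,\omega)g(s)$, with $g$ of combustion or monostable type and nondecreasing near its ignition temperature (or near $0$), and $a(x,\omega)(s-\theta(x,\omega))_+(1-s)$. Here $a$ is bounded away from $0$ and $\infty$, and $\theta$ is bounded away from $1$. Some condition of this kind is needed, since nonnegative homogeneous terms with intermediate zeros can produce terraces.

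\begin{definition}
A number $c^*(e)$ is the \emph{front speed} in the direction $e\in S^{N-1}$ if the following holds for every datum with $\sup u_0<1$ and $\eta\1_{\{x\cdot e\le-R\}}\le u_0\le\1_{\{x\cdot e\le R\}}$ for some $R$. As $t\to+\infty$, $u(t,tx)$ tends in probability to $1$ if $x\cdot e<c^*(e)$, and to $0$ if $x\cdot e>c^*(e)$.
\end{definition}

\begin{theorem}\label{pos}
Let $N\ge1$ and let $f$ be stationary ergodic and satisfy \eqref{H1}, \eqref{H2} and \eqref{H3}. There is a deterministic compact convex set $\W=\{r\xi:0\le r\le w(\xi)\}$, with $0\in\inter\W$, such that:
\begin{enumerate}
\item[(i)] Almost surely, every invading solution with compactly supported datum satisfies, as $t\to+\infty$,
\[
u(t,t\,\cdot)\to1\ \text{ locally uniformly in }\inter\W,\qquad u(t,t\,\cdot)\to\1_\W\ \text{ in }L^1(\R^N).
\]
\item[(ii)] For every compactly supported datum, $\xi\in S^{N-1}$, $c>w(\xi)$ and $R>0$, the supremum of $u(t,\cdot)$ over $B_R(ct\xi)$ tends to $0$ in probability.
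\item[(iii)] The front speed exists in the normal direction at every point of differentiability of $\partial\W$. Formula \eqref{FG} holds, the infimum being taken over all directions that have a front speed.
\end{enumerate}
\end{theorem}

For $N\le3$, \cite{LZ} gives uniform convergence to $0$ away from $\W$. We do not claim this in higher dimension.

\section{Subset of spreading}\label{sub}

Here $f$ satisfies \eqref{H1}-\eqref{H2}, and $\Gamma(t,x)$ is the heat kernel. We mostly omit $\omega$. The letters $C,c$ stand for positive deterministic constants. The construction of $\W$ by subadditivity is that of \cite{LZ}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] Let $u,\tilde u$ be solutions for two reactions that satisfy \eqref{H1} and coincide in $B_R(y)$. If $u(0,\cdot)\le\tilde u(0,\cdot)$ in $B_R(y)$, then
\[
u(t,x)\le\tilde u(t,x)+e^{1+(M+N+1)t+|x-y|-R}.
\]
\item[(b)] There are $\eta\in(\theta,1)$, $c_0>0$, $R_0>1$ and a nonincreasing Lipschitz function $Q$, equal to $\eta$ on $(-\infty,1]$ and to $0$ on $[R_0,+\infty)$, such that $Q(|x|-c_0t)$ and $\varphi(x):=Q(|x|)$ are subsolutions of $\partial_tu=\Delta u+f_0(u)$. The solution of this equation with datum $\varphi$ is invading.
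\end{enumerate}
\end{lemma}

Let $U^y$ be the solution of \eqref{eq} with datum $\varphi(\cdot-y)$. It is nondecreasing in $t$. Define the arrival time
\[
T^y(x):=\min\{t\ge0:\ U^y(t,\cdot)\ge\varphi(\cdot-x)\},
\]
and write $U=U^0$, $T=T^0$. The comparison principle gives
\begin{equation}\label{restart}
U^y(T^y(z)+t,\cdot)\ge U^z(t,\cdot),\qquad T^y(x)\le T^y(z)+T^z(x).
\end{equation}
By Lemma \ref{basic},
\begin{equation}\label{lip}
c|x-y|-C\le T^y(x)\le|x-y|/c_0 .
\end{equation}
In particular $T^y(x)$ is $1/c_0$-Lipschitz in each variable. Moreover $U(t,x)\to1$ uniformly as $t-T(x)\to+\infty$. Conversely, there is $\bar s<1$ such that
\begin{equation}\label{harnack}
t<T(x)-1\quad\Longrightarrow\quad U(t,x)\le\bar s .
\end{equation}
Indeed, $1-U$ is a nonnegative solution of a linear equation with bounded coefficients. Harnack's inequality and monotonicity give $1-U(t+1,\cdot)\le C(1-U(t,x))$ in $B_{R_0}(x)$. So $T(x)\le t+1$ if $U(t,x)$ is close enough to $1$.

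If $u$ has datum supported in $B_R$, then for some $C_R$
\begin{equation}\label{dom}
u(t,\cdot)\le U(t+C_R,\cdot)\qquad\text{for }t\ge1 .
\end{equation}
To see this, note that $u(1,\cdot)\le e^M\Gamma(1,\cdot)*\1_{B_R}$ and $U(2,\cdot)\ge e^{-2M}\Gamma(2,\cdot)*\varphi$. Hence $u(1,\cdot)\le U(2,\cdot)$ outside a fixed ball. Inside this ball $u(1,\cdot)$ is bounded away from $1$, while $U(t,\cdot)$ increases to $1$. If $u$ is also invading, then $u(t+t_1,\cdot)\ge U(t,\cdot)$ for some $t_1$. It is therefore enough to study $U$.

\begin{proposition}\label{shape}
If $f$ is stationary ergodic, there is a deterministic, convex, positively $1$-homogeneous function $\mu$, positive away from $0$, such that almost surely $T(x)=\mu(x)+o(|x|)$. Hence $U(t,t\,\cdot)\to1$ locally uniformly in the interior of $\W:=\{\mu\le1\}$.
\end{proposition}

\begin{proof}
By \eqref{restart}, \eqref{lip} and Kingman's subadditive ergodic theorem, $T(n\xi)/n$ converges almost surely and in $L^1$ for every $\xi$. By the Lipschitz bounds, the limit $\mu(\xi)$ is invariant under all the $\tau_y$, hence deterministic. The same bounds make the convergence uniform in the direction. Taking expectations in \eqref{restart} shows that $\mu$ is subadditive, and \eqref{lip} gives its positivity.
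\end{proof}

\begin{remark}\label{top}
By \eqref{harnack} and \eqref{dom}, for $\lambda\in(\bar s,1)$ the set $t^{-1}\{u(t,\cdot)\ge\lambda\}$ converges almost surely to $\W$, for every invading solution with compactly supported datum. This does not use \eqref{H3}.
\end{remark}

\section{Superset of spreading for nonnegative reactions}\label{super}

We now make the hypotheses of Theorem \ref{pos}. Fix $\xi\ne0$, $\e\in(0,1/2)$ and $q>1$, and write $\mu=\mu(\xi)$. Constants may depend on these quantities. For $k\ge k_0$ set
\[
L_k=\lfloor q^k\rfloor,\qquad a_k=(1-2\e)\mu L_k,\qquad b_k=\e\mu L_k,
\]
with $k_0$ so large that $b_k>4$. The quantity
\[
H_k(y):=\int\Gamma(b_k,y+L_k\xi-z)\,U^y(a_k,z)\,dz\ \in[0,1]
\]
measures the heat that a datum placed at $y$ sends near $y+L_k\xi$, ahead of its own front.

\begin{lemma}\label{budget}
For every $\omega$ and $x$, with $y_k:=x-L_k\xi$,
\[
\sum_{k\ge k_0}H_k(y_k)\,\1_{\{T(x)-T(y_k)\ge(1-\e)\mu L_k\}}\le C .
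\]
\end{lemma}

\begin{proof}
Take $k$ for which the indicator equals $1$, and drop the index. Let $B$ be the ball with centre $x$ and radius $c_0b/2$. Duhamel's formula for $U^y$ gives
\[
H(y)\le Ce^{-cL}+\int_0^a\!\!\int_B\Gamma(a+b-s,x-z)\,f(z,U^y(s,z))\,dz\,ds .
\]
The first term accounts for the initial datum and for $z\notin B$. Both lie at distance at least $cL$ from $x$, and the times involved are of order $L$.

For $z\in B$ and $s\le a$ we have
\[
T(y)+s\le T(x)-b\le T(z)-b/2<T(z)-1 .
\]
By \eqref{restart} and \eqref{harnack}, $U^y(s,z)\le U(T(y)+s,z)\le\bar s$. Hence \eqref{H3} yields
\[
f(z,U^y(s,z))\le Cf(z,U(T(y)+s,z)).
\]
The time $r:=T(x)-T(y)-s$ satisfies $b\le a+b-s\le r\le L|\xi|/c_0$, so that $\Gamma(a+b-s,\cdot)\le C\,\Gamma(r,\cdot)$. Therefore
\[
H_k(y_k)\le Ce^{-cL_k}+C\int_{I_k}\int\Gamma(r,x-z)\,f(z,U(T(x)-r,z))\,dz\,dr,
\]
where $I_k=[b_k,L_k|\xi|/c_0]\cap[0,T(x)]$. The intervals $I_k$ have bounded overlap and $f\ge0$. By Duhamel's formula for $U$, the same integral over $[0,T(x)]$ is at most $U(T(x),x)\le1$. Summing over $k$ concludes the proof.
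\end{proof}

To remove the indicator functions we pass to a stationary limit of the increments of $T$. This device is used in Liggett's proof of the subadditive theorem \cite{Li} and in the construction of Busemann functions \cite{DH}.

\begin{proposition}\label{Hzero}
Almost surely, $H_k(0)\to0$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Let $J$ be uniform in $\{1,\dots,I\}$ and independent of $\omega$. For $n\ge0$ and $k\ge k_0$ set
\[
X_n=T((J+n+1)\xi)-T((J+n)\xi),\quad Y_k=H_k(J\xi),\quad Z_n=T^{J\xi}((J+n)\xi),
\]
and $S_n=X_0+\dots+X_{n-1}$. Each of these variables is bounded independently of $I$. Hence their joint law converges along a sequence $I\to\infty$. We keep the same letters for the limit, which has the following properties.
\begin{itemize}
\item $(Y,Z)$ has the law of $\big((H_k(0))_k,(T(n\xi))_n\big)$, by stationarity of the medium. In particular $Z_n/n\to\mu$ almost surely.
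\item $(X_n)$ is stationary, and $\E X_0=\lim_I\E[T((I+1)\xi)-T(\xi)]/I=\mu$.
\item $S_n\le Z_n$, by \eqref{restart}.
\end{itemize}
By Birkhoff's theorem, $S_n/n$ converges almost surely. Its limit is at most $\mu$ and has mean $\mu$, so it equals $\mu$.

Let $\psi:\R\to[0,1]$ be continuous, equal to $0$ below $(1-\e)\mu$ and to $1$ above $(1-\e/2)\mu$. Sum Lemma \ref{budget} over $x=j\xi$, $1\le j\le I+L_{k_1}$. Before passing to the limit, this gives
\[
\sum_{k=k_0}^{k_1}\E\big[Y_k\,\psi(S_{L_k}/L_k)\big]\le C\,\frac{I+L_{k_1}}I .
\]
Letting $I\to\infty$ and then $k_1\to\infty$, we find that $\sum_kY_k\psi(S_{L_k}/L_k)<\infty$ almost surely. Since $\psi(S_{L_k}/L_k)=1$ for large $k$, we get $Y_k\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
(i) The convergence inside $\W$ is Proposition \ref{shape}. Fix $q>1$. For $\xi\notin\W$, choose $\e$ such that $(1-2\e)\mu(\xi)\ge1$. Then $a_k\ge L_k$. By Proposition \ref{Hzero} and monotonicity in time, the mean of $U(L_k,\cdot)$ over the ball with centre $L_k\xi$ and radius $\sqrt{L_k}$ tends to $0$ almost surely.

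By Fubini's theorem, almost surely this holds for a.e.\ $\xi\notin\W$. We integrate in $\xi$. Since the averaging takes place on the scale $L_k^{-1/2}\to0$ in this variable, we obtain
\[
\int_{B_R\setminus\W}U(L_k,L_k\xi)\,d\xi\to0\qquad\text{for every }R .
\]
For $L_{k-1}\le t\le L_k$ we have $U(t,\cdot)\le U(L_k,\cdot)$, and $L_k/t\le q^2$ when $k$ is large. So the integral of $U(t,t\,\cdot)$ over $B_R\setminus q^2\W$ tends to $0$. Now let $q\downarrow1$ along a sequence. The region outside a large ball is controlled by the bound $U\le e^{C+Ct-|x|}$, which follows from Lemma \ref{basic}(a). This proves (i) for $U$, and hence for all invading solutions with compactly supported datum.

(ii) The variable $U^z(t,x+z)$ has the law of $U(t,x)$. By \eqref{restart} and \eqref{lip},
\[
\E U(t,x)\le\E U(t+|z|/c_0,x+z).
\]
Take $x=t\xi$ with $\xi\notin\W$, and average over $|z|\le\gamma t$ with $\gamma$ small. By (i) and dominated convergence, $\E U(t,t\xi)\to0$, locally uniformly in $\xi\notin\W$. Harnack's inequality and \eqref{dom} give (ii).

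(iii) With (i) and (ii) at hand, we can follow the geometric argument of \cite{LZ}. Let $h(e)=\max_{z\in\W}z\cdot e$, and let $u$ have a front-like datum as in the definition of the front speed.

If $x\cdot e<h(e)$, write $x=y+z$ with $z\in\inter\W$ and $y\cdot e<0$. For large $t$ we have $u(t,tx)\ge U^{ty}(t,tx)$, which tends to $1$ in probability. So $c^*(e)\ge h(e)$ whenever $c^*(e)$ exists.

Suppose now that $e$ is the only outer normal at some $z\in\partial\W$, and that $x\cdot e>h(e)+2\gamma$ with $\gamma>0$. The sets $\lambda(\inter\W-z)$ increase to $\{x'\cdot e<0\}$ as $\lambda\to\infty$. So for $\lambda$ large and $y=2\gamma e-\lambda z$,
\[
\{x':\ |x'-x|\le M+N+3,\ x'\cdot e\le\gamma\}\subset y+\lambda\inter\W .
\]
With probability tending to $1$, we then have $U^{ty}(\lambda t,\cdot)\ge u_0$ in $B_{(M+N+3)t}(tx)$. In that case Lemma \ref{basic}(a) gives
\[
u(t,tx)\le U^{ty}((\lambda+1)t,tx)+e^{1-2t}.
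\]
Since $(x-y)\cdot e>(\lambda+1)h(e)$, the right-hand side tends to $0$ in probability. Thus $c^*(e)=h(e)$.

Finally, a convex body is the intersection of its supporting half-spaces at the points of differentiability of its boundary \cite[Theorem 18.8]{Rock}. This proves \eqref{FG}.
\end{proof}

\section{A medium with no speed of spreading}\label{counter}

Let $N\ge3$ and $k=2N$. We first define a random network, then a reaction term that imitates it.

Threshold networks go back to \cite{MP}. Logic gates made of chemical waves appear in \cite{SKS}, one-way propagation of bistable fronts in \cite{BBC}, and computation in monotone growth models in \cite{BBMS}. No result of these works is used below.

\subsection{The network}

For $n\in\Z^N$ let $\omega_n=(\omega_n^0,\omega_n^1,\dots,\omega_n^k)$. All components are independent. We take $\omega^0_n=1$ with probability $p$ and $\omega_n^0=0$ otherwise, while $\omega_n^i=\pm1$ with equal probabilities for $i\ge1$. The number $p\in(0,1)$ will be chosen last. We call $n_1$ the \emph{level} of the cell $n$.

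The cell $n$ carries the vertices
\[
\va_n^1,\dots,\va_n^k,\qquad \vg_n^2,\dots,\vg_n^k,\qquad \vb_n^1,\dots,\vb_n^N .
\]
Set $d_1=-e_1$ and $d_j=e_j$ for $j\ge2$. The directed edges are:
\begin{itemize}
\item $\va_n^i\to\va^i_{n+e_1\pm e_2}$, open if and only if $\omega_n^i=\pm1$;
\item $\va_n^1\to\vg_n^2$, \ $\va_n^i\to\vg_n^i$ for $2\le i\le k$, and $\vg_n^{i-1}\to\vg_n^i$ for $3\le i\le k$, always open;
\item $\vg_n^k\to\vb_n^1$, open if and only if $\omega_n^0=1$;
\item $\vb_n^j\to\vb_n^{j+1}$ (with $j$ modulo $N$) and $\vb_n^j\to\vb^j_{n+d_j}$, always open.
\end{itemize}
Each vertex meets at most five edges, of which at most three are outgoing.

The intended rule is the following. An $\va$- or $\vb$-vertex becomes active when one open edge reaches it from an active vertex. A $\vg$-vertex needs both of its incoming edges. A set $\mathcal A$ of vertices is \emph{stable} if this rule, applied to $\mathcal A$, activates no further vertex. Note that the $\vb$-vertices never activate anything at a higher level.

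The open edges between $\va$-vertices form $k$ independent families of coalescing simple random walks (see \cite{Ar}), in which the level plays the role of time. We say that $\va_n^i$ is \emph{fed from level} $h<n_1$ if an open path joins some $\va^i_{n'}$ with $n_1'=h$ to it. The probability of this event depends only on $r=n_1-h$; call it $\pi_r$. Let $\nu(m)$ be the probability that the open path from $\va_0^1$ visits $\va_m^1$.

\begin{lemma}\label{walks}
We have $cr^{-1/2}\le\pi_r\le Cr^{-1/2}$ and $\sum_m\nu(m)^k<\infty$. If $n\ne n'$ and $h<n_1\le n_1'$, then
\begin{equation}\label{pair}
\P(\va_n^i\text{ and }\va^i_{n'}\text{ are fed from level }h)\le\pi_{n_1-h}\big(\pi_{n_1'-h}+\nu(n'-n)\big).
\end{equation}
\end{lemma}

\begin{proof}
The walks started at the cells $2je_2$, $j\in\Z$, keep their order. So each site they occupy after $r$ steps corresponds to exactly one $j$ such that the $j$-th walk is there and the $(j+1)$-th is not. By translation invariance, $\pi_r$ is the probability that two neighbouring walks have not met after $r$ steps.

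Until they meet, half of their distance is a walk started at $1$, with steps $-1,0,1$ of probabilities $\frac14,\frac12,\frac14$. The reflection principle gives $\pi_r=4^{-r}\binom{2r+1}r$, which is of order $r^{-1/2}$.

On the level $m_1=s\ge0$, the function $\nu$ has sum $1$ and is at most $C(1+s)^{-1/2}$. Hence
\[
\sum_m\nu(m)^k\le C\sum_{s\ge0}(1+s)^{-(k-1)/2}<\infty .
\]

For \eqref{pair}, choose a feeding path for each of the two vertices. If the paths share a vertex, the second one passes through $\va_n^i$. Then $\va_n^i$ is fed and its forward path visits $\va_{n'}^i$. These two events involve different levels, so their intersection has probability $\pi_{n_1-h}\nu(n'-n)$. Otherwise the two feeding events occur disjointly, that is, they are certified by disjoint sets of variables. By the van den Berg-Kesten-Reimer inequality \cite{Re}, for a finite product measure the probability of disjoint occurrence is at most the product of the probabilities.
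\end{proof}

Let $v>0$, $0<\e\le v/(10N)$ and $C_1\ge2v$ be given. Set
\[
Q_t=\Big\{n\in\Z^N:\ \Big|n-t\Big(ve_1-3\e\sum_jd_j\Big)\Big|_\infty\le\e t\Big\}.
\]
We define the two events of Theorem \ref{main}.
\begin{description}
\item[$E_t^+$:] There is $n\in Q_t$ with $\omega_n^0=1$ such that each $\va_n^i$ is the end of an open path that starts at a cell $n'$ with $n_1'=\lfloor\e t\rfloor$ and $|n'|_\infty\le5\e t$.
\item[$E_t^-$:] Consider the cells with $|n|\le C_1t$ and $n_1\ge vt/2$. At most $t^{N-1/4}$ of their $\va$-vertices are fed from level $\lfloor vt/4\rfloor$, and no such cell has both $\omega_n^0=1$ and all its $\va$-vertices fed from that level.
\end{description}

\begin{proposition}\label{events}
If $p$ is small enough, these events satisfy Theorem \ref{main}(i).
\end{proposition}

\begin{proof}
Both events depend only on the $\omega_n$ with $\e t-1\le n_1\le C_1t$. This gives the independence for $\Lambda=2C_1/\e$.

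In the definition of $E_t^-$, the expected number of fed vertices is $O(t^{N-1/2})$. The expected number of forbidden cells is at most $Cp\,t^Nt^{-k/2}=Cp$. By Markov's inequality, $\P(E_t^-)\ge1/2$ for $p$ small and $t$ large. We fix such a $p$.

Let $Z$ be the number of $n\in Q_t$ such that $\omega_n^0=1$ and all $\va_n^i$ are fed from level $\lfloor\e t\rfloor$. The differences of levels involved lie between $vt$ and $2vt$. By Lemma \ref{walks} and the independence of the $k$ families, $c\le\E Z\le C$ and
\[
\E Z^2\le\E Z+C\sum_{n,n'\in Q_t}t^{-k/2}\big(t^{-k/2}+\nu(n'-n)^k\big)\le C .
\]
Hence $\P(Z\ge1)\ge(\E Z)^2/\E Z^2\ge c$.

A feeding path that ends in $Q_t$ starts at a cell with $|n'|_\infty\le3vt$. By Hoeffding's inequality, outside an event of probability $Ct^Ne^{-ct}$, none of the paths starting at these cells moves by more than $\e t$ in the direction $e_2$ within $2vt$ steps. The feeding paths then start at cells with $|n'|_\infty\le5\e t$. So $\P(E_t^+)\ge c/2$ for large $t$.
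\end{proof}

\subsection{The reaction term}

The constants are chosen in the order in which they appear. None of them depends on $p$.

\paragraph{Sites.} We draw the whole network, including the edges that are not open, in the lattice.

\begin{lemma}\label{drawing}
There is an integer $m$ and an $m\Z^N$-periodic drawing of the network in $\Z^N$ with the following properties. Each edge is a nearest neighbour path with at least three interior points. Distinct paths meet only at common endpoints. Two points of the drawing are at distance $1$ only if they are consecutive on a path. The vertices of the cell $n$ are at distance at least $2$ from the complement of $m(n+[0,1)^N)$.
\end{lemma}

The lattice points of the drawing are called \emph{sites}. Each site $z$ has a weight $\alpha_z$ and a threshold $\beta_z$:
\[
(\alpha_z,\beta_z)=\begin{cases}
(\frac1{20},\frac12)&\text{at the first interior site of an edge},\\[2pt]
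(1,\frac1{40})&\text{at the second interior site of an edge},\\[2pt]
(1,\frac32)&\text{at a $\vg$-vertex},\\[2pt]
(1,\frac12)&\text{at every other site}.
\end{cases}
\]
The first interior site is strong enough to trigger the second one, but too weak to trigger the tail of the edge. This makes the edge one-way. A site is \emph{present} unless it is the first interior site of an edge that is not open.

Let
\[
G_\tau=\int_0^\tau e^{-s}\Gamma(s,\cdot)\,ds,\qquad G=G_\infty .
\]
Thus $G$ is the fundamental solution of $-\Delta+1$. It behaves like $c|x|^{(1-N)/2}e^{-|x|}$ at infinity, and $|\nabla\log G|$ is bounded for $|x|\ge1$. Fix $\ell\ge10$, and then $\tau$, such that
\begin{equation}\label{ell}
\sum_{z\in\Z^N,\ |z|>1}G(\ell z)\le\frac{G(\ell e_1)}{200},\qquad G_\tau(\ell e_1)\ge0.98\,G(\ell e_1).
\end{equation}
The site $z$ will be located at $\ell z$, so the cells have side $P=m\ell$. Let $\tau_1$ be $\tau$ times the largest number of sites on an edge, and set $v=1/(8\tau_1)$.

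\paragraph{Background.} We want the state $1$ to invade much more slowly than the signals travel. Fix a globally Lipschitz function $f_b\in C^1(\R)$, with Lipschitz constant $M_b$, such that
\begin{gather*}
f_b(s)=-s\ \text{ for }s\le\tfrac12,\qquad f_b(s)\ge-s\ \text{ for }s\le1,\qquad f_b'\le-1\ \text{ on }[\tfrac56,\infty),\\
f_b<0\ \text{ on }(0,\tfrac23),\qquad f_b>0\ \text{ on }(\tfrac23,1),\qquad f_b(1)=0,\qquad\int_0^1f_b=0 .
\end{gather*}
Let $\Phi$ be its standing wave: $\Phi''+f_b(\Phi)=0$, $\Phi'<0$, $\Phi(-\infty)=1$, $\Phi(+\infty)=0$. Put $\bar c=Pv/10$. As in \cite{FM}, for $\gamma\in(0,1/8)$ small, every translate of $V=\Phi(x_1-\bar ct)+\gamma$ satisfies
\begin{equation}\label{V}
\partial_tV-\Delta V-f_b(V)=\bar c\,|\Phi'|+f_b(\Phi)-f_b(\Phi+\gamma)\ge\gamma^2 .
\end{equation}
Indeed, $f_b(\Phi)-f_b(\Phi+\gamma)\ge\gamma$ where $\Phi\notin(\frac14,\frac56)$, and $|\Phi'|$ is bounded below elsewhere.

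Fix such a $\gamma$. Obtain $f_0$ by adding to $f_b$ a nonzero smooth function with values in $[0,\gamma^2/2]$ and support in $(\frac23,\frac56)$. Then $\int_0^1f_0>0$. Let $\eta$, $c_0$, $R_0$ be given by Lemma \ref{basic}, and set
\[
M_0=\max_{s\in[0,1]}(f_0(s)+s),\qquad K=2000\,(M_0+\operatorname{Lip}f_0),\qquad \delta'=\min\{\delta/2,1/6\}.
\]

\paragraph{Spots.} Given a height $H\ge K/20$, a temperature $\vartheta\le1/4$ and radii $r_1<r_2$, define
\[
g(x,s)=\zeta(|x|)\,H\min\Big\{1,\ \frac{4(s-\Theta(|x|))_+}{\vartheta},\ \frac{1-s}{\delta'}\Big\}.
\]
Here $\Theta$ and $\zeta$ are continuous and piecewise affine. The function $\Theta$ goes from $\vartheta$ to $\frac23$ on $[r_1,\frac{r_1+r_2}2]$, the function $\zeta$ goes from $1$ to $0$ on $[\frac{r_1+r_2}2,r_2]$, and both are constant elsewhere. Then $0\le g\le H$ and
\begin{equation}\label{g}
\begin{cases}
g=0&\text{if }|x|\ge r_2\text{ or }s\le\vartheta,\\
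g=H&\text{if }|x|\le r_1\text{ and }\frac54\vartheta\le s\le1-\delta'.
\end{cases}
\end{equation}

Let $\rho>0$ be small, and set
\[
\rho_+=1.01^{1/N}\rho,\qquad \sigma=K|B_\rho|\,G(\ell e_1),\qquad \vartheta_z=\beta_z\sigma .
\]
Thus $\sigma$ is the signal that a site of weight $1$ delivers to its neighbours. We define $f$ by adding to $f_0$ the following terms.
\begin{itemize}
\item For each present site $z$, a function $g(x-\ell z,s)$ with height $\alpha_zK$, temperature $\vartheta_z$ and radii $\rho,\rho_+$. The ball $B_{\rho_+}(\ell z)$ is the \emph{spot} of $z$.
\item For each $\vb$-vertex $z$, a second such function, the \emph{lamp}. It has height $K'=2+2N/r^2$, temperature $\vartheta_z$ and radii $r,2r$, where $r<\rho/4$ is small.
\end{itemize}

The function $f$ has independent cells and satisfies \eqref{H1}-\eqref{H2}. It is also bistable. Indeed, it equals $-s$ near $0$, it is positive on $(\frac23,1)$, and its slope on $[\frac56,1]$ is at most $-1$. Where $\zeta<1$, it equals $f_0$ for $s\le\frac23$. Where $\zeta=1$, it is negative for $0<s<\Theta$; on $[\Theta,\frac23]$ it increases until $g$ reaches its height, and stays positive from then on. A lamp lies where $\Theta=\vartheta_z$ and is nondecreasing in $s\le\frac23$, so it preserves this pattern.

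It remains to fix $\rho$ and $r$. In the spot of $z$ we have $f(x,s)+s\le S_z(x)$, where
\[
S_z=(\alpha_zK+M_0)\1_{B_{\rho_+}(\ell z)}+K'\1_{B_{2r}(\ell z)},
\]
and the last term appears only if $z$ carries a lamp. Let $w_z=G*S_z$ and
\[
\gamma_1=\tfrac14\min\{\delta,\ \gamma^2/(M_b+1)\}.
\]
We choose first $\rho$ and then $r$ so small that $\vartheta_z\le1/4$, $K'\ge K$, and the following hold.
\begin{enumerate}
\item[(S1)] Without the lamps, $\sum_zw_z\le\gamma_1$ in $\R^N$. With the lamps, $\sum_zw_z\le2\gamma_1$ outside the spots.
\item[(S2)] $G_\tau(x)\ge0.97\,G(\ell e_1)$ whenever $\big||x|-\ell\big|\le2\rho$.
\item[(S3)] For $z'\ne z$, we have $w_z\le1.05\,\alpha_zK|B_\rho|\,G(\ell(z-z'))$ in the spot of $z'$.
\end{enumerate}
For (S1), note that $\int_{B_\rho}G=O(\rho^2)$, and that the mass $K'|B_{2r}|$ of a lamp tends to $0$ with $r$ because $N\ge3$. Property (S2) follows from \eqref{ell} by continuity. For (S3), note that $\int S_z\le1.04\,\alpha_zK|B_\rho|$ for small $r$, and use the bound on $\nabla\log G$.

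\subsection{The equation follows the network}

Let $u$ be a solution satisfying \eqref{data}. A present site $z$ is \emph{on from time $s$} if $u(t,\cdot)\ge\frac54\vartheta_z$ in $B_\rho(\ell z)$ for all $t\ge s$.

\begin{proposition}\label{lower}
Suppose that the rule of the network activates a vertex by means of vertices that are on from time $s$. Then this vertex is on from time $s+\tau_1$. If a $\vb$-vertex $z$ is on from time $s$, then $u(t,x)>1-\delta$ for $t\ge s+1$ and $|x-\ell z|\le r\sqrt{\delta/2}$.
\end{proposition}

\begin{proof}
Let $z$ be a present site. Let $\mathcal Z$ be a set of neighbours of $z$ that are on from time $s$ and have total weight at least $\frac43\beta_z$. Let $y$ solve
\[
\partial_ty=\Delta y-y+\sum_{z'\in\mathcal Z}\alpha_{z'}K\1_{B_\rho(\ell z')},\qquad y(s,\cdot)=0 .
\]
By (S1), $y\le1/2$. At points where $u<y$, \eqref{g} and the inequality $f_0(u)\ge-u$ show that $u$ is a supersolution of this equation. Hence $u\ge y$. By (S2), for $t\ge s+\tau$ we get
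\[
u\ge0.97\cdot\tfrac43\beta_z\sigma\ge\tfrac54\vartheta_z\qquad\text{in }B_\rho(\ell z).
\]
So $z$ is on from time $s+\tau$.

Along an open edge, each site has weight at least $\frac43$ times the threshold of the next one, unless the next one is a $\vg$-vertex. In that case the two incoming sites have total weight $2=\frac43\cdot\frac32$. This proves the first assertion.

For the second one, compare $u$ in $B_r(\ell z)$ with
\[
y=(1-\delta')\min\{1,t-s\}\big(1-|x-\ell z|^2/r^2\big).
\]
Where $u<y$, we have $f(x,u)\ge K'-1\ge\partial_ty-\Delta y$. Hence $u\ge y$, which gives the claim.
\end{proof}

For a set $\mathcal A$ of vertices, let $\Sigma(\mathcal A)$ be the set of present sites of the following three kinds: the vertices of $\mathcal A$, the interior sites of edges with head in $\mathcal A$, and the interior sites of open edges with tail in $\mathcal A$.

\begin{proposition}\label{upper}
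Let $t$ be large, depending only on $R$ in \eqref{data}. Let $\mathcal A$ be a stable set that contains all vertices of level at most $vt/4$. Then, with $\bar x=Pvt/8$,
\[
u(t,x)\le\bar u(x):=e^{\bar x-x_1}+\sum_{z\in\Sigma(\mathcal A)}w_z(x)\qquad\text{for }x_1\ge\bar x .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the main front stays behind $\bar x$.} Let $w$ be the sum of the $w_z$ over all present sites, and let $\tilde u=u-w$. Then
\[
\partial_t\tilde u-\Delta\tilde u=f(x,u)+w-\sum_zS_z .
\]
Inside a spot, the right-hand side is at most $-u+w=-\tilde u\le f_b(\tilde u)$. Outside the spots, by (S1), it is at most
\[
f_b(u)+\gamma^2/2+w\le f_b(\tilde u)+\gamma^2/2+(M_b+1)w\le f_b(\tilde u)+\gamma^2 .
\]
By \eqref{V} and \eqref{data}, it follows that $\tilde u(s,x)\le\Phi(x_1-\bar cs-R')+\gamma$ for some $R'$ depending only on $R$. Since $\bar c<Pv/8$, for $t$ large we deduce that $u(s,x)\le1/2$ whenever $s\le t$, $x_1\ge\bar x$ and $x$ lies outside the spots.

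In $(0,t)\times\{x_1>\bar x\}$, the function $u$ therefore solves
\begin{equation}\label{reduced}
\partial_su=\Delta u-u+\tilde F(x,u),
\end{equation}
where $\tilde F(x,u)=f(x,u)+u$ in the spots and $\tilde F=0$ elsewhere. We extend $\tilde F$ by $\tilde F(x,1)$ for $u>1$.

\emph{Step 2: $\bar u$ is a supersolution of \eqref{reduced}.} Write $\Sigma=\Sigma(\mathcal A)$. We have $-\Delta\bar u+\bar u=\sum_{z\in\Sigma}S_z$. So it suffices to show that $\bar u<\vartheta_z$ in the spot of each present site $z\notin\Sigma$, for then $\tilde F(x,\bar u)=0$ there.

Edges have bounded length, so such a spot lies in $\{x_1\ge Pvt/5\}$ when $t$ is large. There the exponential term of $\bar u$ is at most $\sigma/1000$. Let $A_z$ be the total weight of the neighbours of $z$ that belong to $\Sigma$. By (S3) and \eqref{ell}, in the spot of $z$,
\[
\bar u\le\Big(1.05\,\Big(A_z+\frac1{200}\Big)+\frac1{1000}\Big)\sigma .
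\]
There are three cases.
\begin{itemize}
\item $z$ is interior to an edge. The head of the edge is not in $\mathcal A$. Either its tail is not in $\mathcal A$, or the edge is not open and its first interior site is absent. So $A_z=0$ and $\bar u<\sigma/40$.
\item $z$ is an $\va$- or $\vb$-vertex. By stability, no incoming edge contributes to $A_z$. The outgoing ones contribute at most $3/20$. So $\bar u<\sigma/2$.
\item $z$ is a $\vg$-vertex. By stability, at most one incoming edge contributes. So $A_z\le1+3/20$ and $\bar u<3\sigma/2$.
\end{itemize}
In each case $\bar u<\vartheta_z$. Finally, $u\le1\le\bar u$ on $\{x_1=\bar x\}$, and $u_0=0$ in $\{x_1>\bar x\}$. The comparison principle concludes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The reaction $f$, its Lipschitz constant $M$, and $P$, $v$, $c_0$ have been fixed. Choose $\e\le v/(10N)$ with $6\sqrt N\,P\e\le c_0/4$, and let $D=B_{P\e}(Pve_1)$. Choose $C_1\ge2v$ so large that, for large $t$, the cells with $|n|>C_1t$ are at distance more than $(M+N+3+P\e)t$ from $tD$. Then take $p$ from Proposition \ref{events}. This gives (i). We now prove (ii).

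\emph{On $E_t^+$.} By Lemma \ref{basic}(b), $u\ge\eta$ in $B_{c_0t/4}$ at all times after $t/4$. Hence all vertices of the cells with $|n'|_\infty\le5\e t$ are on from time $t/4$.

Let $n\in Q_t$ be the cell provided by $E_t^+$. Its feeding paths have at most $2vt$ edges. By Proposition \ref{lower}, all the $\va_n^i$ are on from time $t/4+2vt\tau_1=t/2$. Since $\omega_n^0=1$, the vertex $\vb_n^1$ is on from time $t/2+k\tau_1$.

Every cell $n''$ meeting $tD$ has the form $n''=n+\sum_jm_jd_j$ with $0\le m_j\le5\e t+1$. So an open path with at most $vt+2N$ edges leads from $\vb_n^1$ to $\vb^N_{n''}$. The latter vertex is therefore on from time $5t/8+C$. By Proposition \ref{lower}, $u(t,\cdot)>1-\delta$ in a ball of radius $r\sqrt{\delta/2}$ contained in the cell $n''$. We decrease $\kappa$ to this radius if necessary.

\emph{On $E_t^-$.} Replace $\omega_n^0$ by $0$ for all $|n|>C_1t$. By Lemma \ref{basic}(a), this changes $u(t,\cdot)$ in $tD$ by at most $e^{-t}$. In the modified medium, let $h=\lfloor vt/4\rfloor$ and let $\mathcal A$ consist of:
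\begin{itemize}
\item all vertices of level at most $h$;
\item the $\va$-vertices fed from level $h$;
\item the vertices $\vg_n^i$ such that $\va_n^1,\dots,\va_n^i$ are all fed from level $h$;
\item all $\vb$-vertices of level less than $vt/2$.
\end{itemize}
This set is stable. This is clear for the $\va$- and $\vg$-vertices. A $\vb$-vertex of level at least $vt/2$ receives edges only from $\vb$-vertices of equal or higher level and from the vertex $\vg_n^k$ of its cell. By the definition of $E_t^-$ and the modification of the medium, either $\vg_n^k\notin\mathcal A$ or its edge is not open.

We apply Proposition \ref{upper}. Within distance $P\e t$ of $tD$, the set $\Sigma(\mathcal A)$ contains no lamp. Moreover, each of its sites in this region lies at bounded distance from a fed $\va$-vertex, so there are at most $Ct^{N-1/4}$ of them. The remaining sites and the term $e^{\bar x-x_1}$ contribute $O(e^{-ct})$ in $tD$. By (S1), and since $\int w_z\le C$, we conclude that
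\[
\sup_{tD}u(t,\cdot)\le\gamma_1+Ce^{-ct}<\delta,\qquad\int_{tD}u(t,x)\,dx\le Ct^{N-1/4}
\]
for large $t$. This proves (ii).
\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{basic}]
(a) The function $\psi=\exp\big(\sqrt{1+|x-y|^2}+(M+N+1)t-R\big)$ satisfies $\partial_t\psi\ge\Delta\psi+M\psi$, and $\psi\ge1$ outside $B_R(y)$. Hence $u-\tilde u\le\psi$.

(b) This is the classical construction of \cite{AW}. Choose $\eta\in(\theta,1)$ with $\int_0^\eta f_0>0$. Then $\int_s^\eta f_0>0$ for all $s\in[0,\eta)$. Consider
\[
q''+2c_0q'+f_0(q)=0,\qquad q(0)=\eta,\quad q'(0)=0 .
\]
For $c_0=0$, conservation of energy shows that $q$ decreases to $0$ in finite time, with negative slope. By continuity the same is true for some small $c_0>0$. Extend $q$ by $\eta$ to the left and by $0$ to the right, and put $Q=q(\cdot-r_0)$ with $r_0=1+(N-1)/c_0$.

Wherever $Q'(|x|-c_0t)\ne0$ we have $(N-1)/|x|\le c_0$, and the two subsolution inequalities follow. The solution with datum $\varphi$ increases in time to a steady state that is at least $\eta$ everywhere. Since $f_0>0$ on $[\eta,1)$, this steady state is $1$.
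\end{proof}

\begin{proof}[Proof of Lemma \ref{drawing}]
We first draw the network $\Z^N$-periodically in $\R^N$, using segments parallel to the axes and with rational endpoints. Up to translation there are finitely many vertices and edges.

Put the vertices of the cell $0$ at distinct points of $(0,1)^N$. Start the edges that meet a given vertex along distinct coordinate half-axes, which is possible because $5\le2N$. Continue each of these short stubs by $N$ much shorter steps, one along each axis, so that the stubs remain disjoint. Then join the two stubs of each edge by a staircase of short steps that change the coordinates cyclically. Each new value of a coordinate is chosen different, modulo $1$, from the values used elsewhere.

Since $N\ge3$, any two segments parallel to the axes have a coordinate that is constant on both. By the choice of the values, distinct edges, including distinct translates of one edge, meet only at common endpoints. Erasing loops makes each edge a simple arc.

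Finally, multiply the drawing by an integer $m$ such that all vertices and corners lie in $10\Z^N$. The lattice points of the resulting drawing have the stated properties.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} S.~Armstrong, P.~Cardaliaguet, Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{AW} D.~G. Aronson, H.~F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, \emph{Adv. Math.} 30 (1978).
\bibitem{Ar} R.~Arratia, \emph{Coalescing Brownian motions on the line}, Ph.D. thesis, University of Wisconsin, 1979.
\bibitem{BBMS} P.~Balister, B.~Bollob\'as, R.~Morris, P.~Smith, Uncomputability of critical probabilities for monotone cellular automata, preprint (2022).
\bibitem{BBC} H.~Berestycki, J.~Bouhours, G.~Chapuisat, Front blocking and propagation in cylinders with varying cross section, \emph{Calc. Var. Partial Differential Equations} 55 (2016).
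\bibitem{DH} M.~Damron, J.~Hanson, Busemann functions and infinite geodesics in two-dimensional first-passage percolation, \emph{Comm. Math. Phys.} 325 (2014).
\bibitem{DGM} A.~Ducrot, T.~Giletti, H.~Matano, Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations, \emph{Trans. Amer. Math. Soc.} 366 (2014).
\bibitem{FS} W.~M. Feldman, P.~E. Souganidis, Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations, \emph{J. Math. Pures Appl.} 108 (2017).
\bibitem{FM} P.~C. Fife, J.~B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, \emph{Arch. Ration. Mech. Anal.} 65 (1977).
\bibitem{FI} J.~Fischer, J.~Ingmanns, Quantitative homogenization of forced geometric motions through random fields of obstacles, arXiv:2603.12179.
\bibitem{GF} J.~G\"artner, M.~I. Freidlin, The propagation of concentration waves in periodic and random media, \emph{Dokl. Akad. Nauk SSSR} 249 (1979).
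\bibitem{GR} T.~Giletti, L.~Rossi, Stability of propagating terraces in spatially periodic multistable equations in $\R^N$, arXiv:2503.07128.
\bibitem{GHR} H.~Guo, F.~Hamel, L.~Rossi, Reaction-diffusion equations in periodic media: spreading speeds and spreading sets, arXiv:2609.18795.
\bibitem{Li} T.~M. Liggett, An improved subadditive ergodic theorem, \emph{Ann. Probab.} 13 (1985).
\bibitem{LZ} J.~Lin, A.~Zlato\v s, Stochastic homogenization for reaction-diffusion equations, \emph{Arch. Ration. Mech. Anal.} 232 (2019).
\bibitem{LS} P.-L. Lions, P.~E. Souganidis, Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media, \emph{Comm. Partial Differential Equations} 30 (2005).
\bibitem{MP} W.~S. McCulloch, W.~Pitts, A logical calculus of the ideas immanent in nervous activity, \emph{Bull. Math. Biophys.} 5 (1943).
\b4ibitem{NR} J.~Nolen, L.~Ryzhik, Traveling waves in a one-dimensional heterogeneous medium, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).
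\bibitem{NX} J.~Nolen, J.~Xin, Asymptotic spreading of KPP reactive fronts in incompressible space-time random flows, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).
\bibitem{Re} D.~Reimer, Proof of the van den Berg-Kesten conjecture, \emph{Combin. Probab. Comput.} 9 (2000).
\bibitem{Rock} R.~T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.
\bibitem{Ro} L.~Rossi, The Freidlin-G\"artner formula for general reaction terms, \emph{Adv. Math.} 317 (2017).
\bibitem{SKS} O.~Steinbock, P.~Kettunen, K.~Showalter, Chemical wave logic gates, \emph{J. Phys. Chem.} 100 (1996).
\bibitem{W} H.~F. Weinberger, On spreading speeds and traveling waves for growth and migration models in a periodic habitat, \emph{J. Math. Biol.} 45 (2002).
\bibitem{ZZ} Y.~P. Zhang, A.~Zlato\v s, Long time dynamics for combustion in random media, \emph{Arch. Ration. Mech. Anal.} 243 (2022).
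\bibitem{Zi} B.~Ziliotto, Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{Z1} A.~Zlato\v s, Propagation of reactions in inhomogeneous media, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{Z2} A.~Zlato\v s, Existence and non-existence of transition fronts for bistable and ignition reactions, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017).
\end{thebibliography}

\end{document}
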